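\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\kk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\A}{\mathcal A}
\newcommand{\hA}{\widehat{\mathcal A}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\sB}{\mathsf B}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\Cw}{\mathscr C_w}
\newcommand{\Cwv}{\mathscr C_{w,v}}
\newcommand{\tCw}{\widetilde{\mathscr C}_w}
\newcommand{\tCwv}{\widetilde{\mathscr C}_{w,v}}
\newcommand{\D}{\mathscr D}
\newcommand{\sS}{\mathscr S}
\newcommand{\sT}{\mathscr T}
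\newcommand{\tB}{\widetilde B}
\newcommand{\La}{\Lambda}
\newcommand{\bD}{\overline\Delta}
\newcommand{\bN}{\overline\nabla}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\dM}{\mathrm M}
\newcommand{\hconv}{\mathbin{\nabla}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\END}{END}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\wt}{wt}

\title[Monoidal seeds and highest weight structures]
{Monoidal seeds and highest weight structures\\ on the categories $\tCwv$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cluster algebras, Highest weight categories, Monoidal seeds,
Quiver Hecke algebras, Richardson varieties}

\begin{document}

\begin{abstract}
Let $R$ be a symmetric quiver Hecke algebra in characteristic zero, and let
$\tCwv$ be the localized category attached to an open Richardson variety.
We prove that every monoidal seed in the mutation class constructed by
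Kashiwara, Kim, Oh and Park makes $\tCwv$ an affine highest weight category.
The weights are the $g$-vectors with the dominance order. The endomorphism
ring of a standard object is a tensor power of the ring of symmetric
functions, and the proper standard objects categorify the Laurent monomials
of the seed, up to one common factor. It follows that the Laurent expansion
of a simple module in any seed is given by a Kazhdan--Lusztig formula, that
two simple modules with a non-split extension are comparable in every seed,
and that the Euler form of $\tCwv$ is computed by the infrared formula for
Schur indices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The finite-dimensional graded modules over a \emph{quiver Hecke algebra} $R$
form a monoidal category whose Grothendieck ring is the quantum coordinate
ring of a maximal unipotent subgroup (\cite{KL09,R08}). Weyl group elements
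$v\le w$ determine monoidal subcategories $\Cwv\subset\Cw$ (\cite{KKOP18}).
Inverting central determinantial modules gives categories $\tCw$ and $\tCwv$,
which correspond to the unipotent cell and to the \emph{open Richardson
variety} (\cite{KKOP21,KKOP23}).

When $R$ is symmetric, $\Cw$ is a \emph{monoidal categorification} of a
quantum cluster algebra (\cite{HL10,KKKO18}). Kashiwara, Kim, Oh and Park
\cite{KKOP26} recently constructed monoidal seeds $\sS_{\underline w,v}$ of
$\Cwv$, and showed that they lie in one mutation class (see also \cite{Bi26}).
Each seed $\sS$ of this class embeds $K(\Cwv)$ into a quantum torus with basis
$\{X^g\}$. This is a statement about composition factors. It does not describe
the extensions between simple modules, and a monomial $X^g$ with a negative
exchangeable exponent is not the class of any object.

Extensions have been studied by a different method. Kato \cite{Kato14} and
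Brundan, Kleshchev and McNamara \cite{BKM14} in finite type, and Murata
\cite{Mu24} in general, showed that the PBW basis of a reduced expression of
$w$ comes from an \emph{affine highest weight structure} on $\Cw$, in the sense
of \cite{Kl15}. The standard modules are products of cuspidal modules. This
accounts for finitely many of the seeds of $\Cw$, of which there are usually
infinitely many. It does not apply to a general $\Cwv$, which need not contain
the cuspidal factors of its simple modules.

In this paper we show that, after localization, \emph{every seed is a highest
weight structure}. For $\ell\ge0$, set
\[
\sB_\ell=\kk[\,z_{k,m}\mid 1\le k\le \ell,\ m\ge1\,],\qquad \deg z_{k,m}=2m .
\]
This is the $\ell$-th tensor power of the ring of symmetric functions.

\begin{thm}\label{thm:main}
Let $R$ be a symmetric quiver Hecke algebra over a field $\kk$ of
characteristic $0$. Let $v\le w$ and $\ell=\ell(w)-\ell(v)$. Let
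$\sS=(M_j)_{j\in J}$ be any seed mutation equivalent to
$\sS_{\underline w,v}$. Then the self-dual simple objects $L(g)$ of $\tCwv$
are parametrized by their $g$-vectors $g\in\Z^J$, and the following hold.
\begin{enumerate}[\rm(i)]
\item $\tCwv$ is an affine highest weight category over $\sB_\ell$ for the
dominance order of $\sS$ {\rm(}Definition~\ref{def:hw}{\rm)}.
\item Its standard and proper costandard objects satisfy
\[
\dim\Ext^i\bigl(\Delta(g),q^d\,\bN(h)\bigr)=\delta_{i,0}\,\delta_{d,0}\,\delta_{g,h},
\]
and BGG reciprocity holds.
\item There is a power series $\Psi_\sS$ in the $y$-variables of $\sS$, with
constant term $1$, such that the proper standard objects have Laurent
expansions
\[
[\bD(g)]=X^g\,\Psi_\sS\qquad\text{for all }g\in\Z^J .
\]
\end{enumerate}
\end{thm}

For $v=\mathrm{id}$, the series $\Psi=\Psi_\sS$ satisfies
$[\D M^a]=\Psi^{-1}X^{-a}\Psi$, where $M^a$ is a cluster monomial and $\D$ is
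the duality of the rigid category $\tCw$. Thus $\Psi^{-1}$ plays the role of
the Donaldson--Thomas series of the seed. For general $v$, the series
$\Psi_\sS$ is obtained from this case by setting some variables equal to $0$.
Theorem~\ref{thm:main} turns Laurent expansions into homological invariants.

\begin{coro}\label{cor:main}
Let $L,L'$ be self-dual simple objects of $\tCwv$. In any seed $\sS$ as above,
write $[L]\,\Psi_\sS^{-1}=\sum_g P_{L,g}(q)X^g$.
\begin{enumerate}[\rm(i)]
\item We have $P_{L,g}=\sum_{i,d}(-1)^iq^d\dim\Ext^i(\Delta(g),q^dL)$.
\item The spaces $\Ext^i(L,q^dL')$ are finite-dimensional, and
\[
\sum_{i,d}(-1)^iq^d\dim\Ext^i(L,q^dL')
=(q^2;q^2)_\infty^{\ell}\sum_gP_{L,g}\,P_{L',g}.
\]
\item If $\Ext^1(L,q^dL')\ne0$ for some $d$, then the $g$-vectors of $L$ and
$L'$ are comparable in the dominance order of every seed.
\end{enumerate}
\end{coro}

The right-hand side of (ii) has the form of the infrared formula of C\'ordova,
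Gaiotto and Shao for Schur indices with line defects (\cite{CS16,CGS16}).
Gaiotto, Grygoryev and Li \cite{GGL24} proposed, on physical grounds, that such
a series is the character of a space of morphisms in a monoidal category which
is independent of the seed. Part (ii) proves a statement of this kind for
$\tCwv$.

The proof has three steps. First, we obtain $\bD(g)$ in $\tCw$ as the limit of
the objects $M^{g+a}\circ\D M^a$ as $a\to\infty$. Products of this shape
underlie Qin's triangular bases (\cite{Qin17}, see also \cite{KK19}). In the
limit, the positivity of the grading forces the vanishing in
Theorem~\ref{thm:main}\,(ii) for $g\ne h$. Second, the case $g=h$ depends on
the self-extensions of a large cluster monomial. We show that their dimensions
do not change under mutation, so that they can be read off from Murata's
theorem. Third, we use the realization of $\sS$ as a subseed of a seed of
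$\Cw$, given in \cite{KKOP26}, to pass from $\tCw$ to $\tCwv$ by a central
reduction.

We do not settle Conjecture~1 of \cite{KKOP26}, nor the question of whether
every real simple module is a cluster monomial. The results here are
independent of both.

In Section~\ref{sec:prelim} we fix the notion of highest weight category and
state the known results that we use. The three steps above occupy
Sections~\ref{sec:proper}, \ref{sec:self}--\ref{sec:Cw} and \ref{sec:Cwv}.
Corollary~\ref{cor:main} is proved in Section~\ref{sec:app}.

\subsection*{Convention}
\begin{enumerate}[\rm(i)]
\item $\N=\Z_{\ge0}$ and $(q^2;q^2)_n=\prod_{m=1}^n(1-q^{2m})$.
\item Morphisms have degree $0$, and $\Ext$ is the Yoneda extension group. We
write $\END(X)=\bigoplus_d\Hom(q^dX,X)$.
\item A \emph{factor} of an object is a composition factor. Serre
subcategories are assumed to be stable under grading shifts.
\end{enumerate}

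\section{Preliminaries}\label{sec:prelim}

\subsection{Positive categories}
Let $\A$ be a $\kk$-linear abelian category whose objects have finite length,
with a shift functor $q^{1/2}$ and a contravariant involution $*$ which inverts
the shift. We call $\A$ \emph{positive} if each simple object is uniquely of the
form $q^dL$ with $L$ self-dual, if $\Hom(L,L)=\kk$, and if
\[
\Ext^1(L,q^dL')=0\quad\text{unless }d\in\Z_{\ge1}
\]
for self-dual simple objects $L,L'$. We say that $q^dL$ has \emph{degree} $d$.

As in any mixed category (\cite[\S4.1]{BGS96}), each $X\in\A$ has a functorial
quotient $X_{\le d}$ which collects its factors of degree $\le d$, and
$X\mapsto X_{\le d}$ is exact. The factors of lowest degree lie in the head, and
those of highest degree lie in the socle. We have $\Ext^i(L,q^dL')=0$ for $d<i$.
In particular,
\begin{equation}\label{eq:van}
\Ext^\bullet(X,Y)=0\quad\text{if all degrees of $X$ exceed all degrees of $Y$.}
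\end{equation}

Let $\hA$ be the abelian category of inverse systems $X=(X_{\le d})_d$ in $\A$
in which each term is the truncation of the later ones. Such an $X$ has
finitely many factors in degrees $\le d$, for each $d$. For $X,Y\in\hA$ we set
$\Ext^i(X,Y^*)=\Ext^i(X_{\le d},(Y_{\le d})^*)$ with $d\gg0$. By \eqref{eq:van}
this is well defined and has long exact sequences in both variables. It is
symmetric in $X$ and $Y$.

\subsection{Affine highest weight categories}
Suppose that the self-dual simple objects $L(g)$ of $\A$ are indexed by a poset
with finite intervals. An \emph{ideal} will mean a set $\Omega$ consisting of
all elements below one of finitely many given elements. Let $\A_\Omega$ be the
Serre subcategory generated by the $L(g)$ with $g\in\Omega$. We write
$\A_{\preceq g}$ when $\Omega$ is generated by $g$.

Let $\sB=\sB_\ell$. A \emph{standard family} over $\sB$ consists of objects
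$\Delta(g)\in\hA_{\preceq g}$ with head $L(g)$, such that
$\END(\Delta(g))\simeq\sB$ and $\Delta(g)$ is free over $\sB$. We set
\[
\bD(g)=\Delta(g)/\sB_{>0}\Delta(g),\qquad \bN(g)=\bD(g)^*,
\]
and we require that $L(g)$ occurs only once in $\bD(g)$, shifts included.
Freeness means that $[\Delta(g)]=(q^2;q^2)_\infty^{-\ell}\,[\bD(g)]$.

\begin{definition}[cf.\ \cite{Kl15}]\label{def:hw}
The category $\A$ is an \emph{affine highest weight category} over $\sB$ if it
has a standard family with the following property. For each ideal $\Omega$ and
each $g\in\Omega$, the object $L(g)$ has a projective cover $P_\Omega(g)$ in
$\hA_\Omega$. Moreover $P_\Omega(g)$ has a finite filtration whose top layer is
$\Delta(g)$ and whose other layers are direct sums of shifts of objects
$\Delta(h)$ with $h\succ g$.
\end{definition}

The posets below are unbounded in both directions, which is why projective
covers are taken in $\hA_\Omega$.

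\begin{lem}\label{lem:crit}
For a standard family, the following conditions are equivalent.
\begin{enumerate}[\rm(a)]
\item It has the property in Definition~\ref{def:hw}.
\item $\Ext^i(\Delta(g),q^dL(h))=0$ for all $i>0$ and all $d$, unless $h\succ g$.
\item $\dim\Ext^i(\Delta(g),q^d\bN(h))=\delta_{i,0}\delta_{d,0}\delta_{g,h}$.
\end{enumerate}
If they hold, then $(P_\Omega(g):q^d\Delta(h))=[\bD(h):q^dL(g)]$ for
$g,h\in\Omega$.
\end{lem}

\begin{proof}
(a)$\Rightarrow$(b). In $\A_\Omega$, statement (b) follows from the filtration
of $P_\Omega(g)$ by descending induction on $g$, since only finitely many
elements of $\Omega$ lie above $g$. Extension groups in $\A$ are the direct
limits of those in the $\A_\Omega$.

(b)$\Rightarrow$(c). This is immediate if $h\not\succ g$. If $h\succ g$, then by
symmetry we must show that $\Ext^\bullet(\bD(h),q^dL(g'))=0$ for $g'\preceq g$.
This holds for $\Delta(h)$ by (b). It holds for $\bD(h)$ because $\bD(h)$ has a
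Koszul resolution whose $i$-th term is a sum of copies of $\Delta(h)$ shifted by
at least $i$.

(c)$\Rightarrow$(a). Embedding $L(h)$ in $\bN(h)$ gives (b) for $i=1$. Hence
\begin{equation}\label{eq:ext1}
\Ext^1(L(g),q^dL(h))\simeq\Hom(\rad\Delta(g),q^dL(h))\qquad\text{if }h\not\succ g.
\end{equation}
By \eqref{eq:ext1} and symmetry, $\bigoplus_{h\in\Omega}\Ext^1(L(g),q^dL(h))$ is
finite-dimensional for each $g$ and $d$. So $P_\Omega(g)$ exists.

Consider objects $X\in\hA_\Omega$ such that $\Ext^1(X,q^d\bN(h))=0$ for all
$h\in\Omega$ and all $d$, and such that the set $\Sigma(X)$ of $h\in\Omega$ with
$\Hom(X,q^d\bN(h))\ne0$ for some $d$ is finite. The object $P_\Omega(g)$ is one
of them. Let $h$ be minimal in $\Sigma(X)$. Then $\Ext^1(X,q^dL(h'))=0$ for all
$h'\preceq h$. So the projection of $X$ onto the $L(h)$-isotypic part of its
head lifts, degree by degree, to a surjection onto a sum of shifts of
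$\Delta(h)$. By (c), the kernel $X'$ is an object of the same kind, with
$\Sigma(X')=\Sigma(X)\setminus\{h\}$. Induction gives the filtration.

Finally, by (c) the multiplicity of $q^d\Delta(h)$ in $P_\Omega(g)$ is
$\dim\Hom(P_\Omega(g),q^d\bN(h))$, which equals $[\bD(h):q^dL(g)]$.
\end{proof}

\subsection{Quiver Hecke algebras and localization}
From now on $R$ is symmetric and $\operatorname{char}\kk=0$. We use the notation
of \cite{KKOP26}. In particular, $\mathrm W(X)$ (resp.\ $\mathrm W^*(X)$) is the
set of $\gamma$ such that $e(\gamma,*)X\ne0$ (resp.\ $e(*,\gamma)X\ne0$). The
category $\Cw$ is defined by $\mathrm W(X)\subset w\mathsf Q_-$, the category
$\mathscr C_{*,v}$ by $\mathrm W^*(X)\subset v\mathsf Q_+$, and
$\Cwv=\Cw\cap\mathscr C_{*,v}$. We allow gradings by $\frac12\Z$ and write
\[
XY=q^{(\wt X,\wt Y)/2}\,X\circ Y,\qquad\text{so that }(XY)^*\simeq Y^*X^* .
\]
By \cite{VV11,R12}, each $R(\beta)$ is graded Morita equivalent to a
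non-negatively graded algebra whose degree zero part is a product of copies of
$\kk$, with the self-dual simple modules in degree $0$. Hence $\Cwv$ is positive.

Let $M$ and $L$ be self-dual simple modules with $M$ real. We denote by
$M\hconv L$ the self-dual shift of the head of $ML$, and by $\La(M,L)$ the degree
of the R-matrix. We use the following facts
(\cite{KKKO15}, \cite[\S3.2 and Theorem 4.1.1]{KKKO18}).
\begin{enumerate}[\rm(R1)]
\item The head of $ML$ is $q^{-\La(M,L)/2}(M\hconv L)$, and the socle of $LM$ is
$q^{\La(M,L)/2}(M\hconv L)$. Both are simple.
\item $\La(M^n,L)=n\La(M,L)$. If $S$ is a factor of a product $LL'$ of simple
modules, then $\La(M,S)\le\La(M,L)+\La(M,L')$.
\item $\La(M,M\hconv L)=\La(M,L)$. Every other factor $S$ of $ML$, or of $LM$,
satisfies $\La(M,S)<\La(M,L)$.
\end{enumerate}
The \emph{mirror} statements, for $L\hconv M$ and $\La(-,M)$, also hold. By
positivity, (R1) gives the lowest degree of $ML$ and the highest degree of $LM$.

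The real simple module $C=\prod_i\dM(w\La_i,v\La_i)$ is a graded central object
of $\Cwv$, and $\tCwv$ is the localization in which $C$ is invertible
(\cite{KKOP21,KKOP23}). As an abelian category, $\tCwv$ is the direct limit of
copies of $\Cwv$ along $X\mapsto XC$. So its extension groups are the direct
limits of those of $\Cwv$. Since $\La(C,L)$ depends only on $\wt L$, the duality
$*$ extends, $\tCwv$ is positive, and (R1)--(R3) hold in $\tCwv$.

\begin{lem}[cf.\ \cite{KKOP21}]\label{lem:ff}
The functor $X\mapsto XC$ on $\Cwv$ is fully faithful, and its image is closed
under subquotients. Hence the same is true of $\Cwv\to\tCwv$.
\end{lem}

\begin{proof}
Let $Y\subset CX$ be a submodule, and let $Y'\subset XC$ be its image under the
central isomorphism. That isomorphism is a scalar on $CC$, so naturality gives
$YC=CY'$ inside $CXC$. By \cite[Lemma 3.1]{KKKO15} there is $X'\subset X$ with
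$Y\subset CX'$ and $X'C\subset Y'$. Comparing dimensions, we get $Y'=X'C$. For
fullness, apply this to the graph of a homomorphism.
\end{proof}

The category $\tCw=\widetilde{\mathscr C}_{w,\mathrm{id}}$ is rigid
(\cite{KKOP23}). We write $\D X$ for the right dual, with evaluation
$X\,\D X\to\one$. Convolution is exact, so
\begin{equation}\label{eq:adj}
\Ext^i(Y\,\D X,Z)\simeq\Ext^i(Y,ZX),\qquad
\Ext^i(XY,Z)\simeq\Ext^i(Y,\D X\,Z).
\end{equation}

\subsection{Monoidal seeds}\label{ssec:seeds}
Let $\sT=(M_j)_{j\in K}$ be a seed of $\Cw$ in the canonical mutation class,
with exchange matrix $\tB$. Let $\La$ be the skew-symmetric form on $\Z^K$ with
$\La(e_i,e_j)=\La(M_i,M_j)$. The quantum torus has the multiplication
$X^aX^b=q^{-\La(a,b)/2}X^{a+b}$. For $a\in\Z^K$ and $n\in\Z^{K^\ex}$, put
\[
a\cdot n=\sum_{j\in K^\ex}a_jn_j,\qquad \min a=\min_{j\in K^\ex}a_j,\qquad
y^n=X^{\tB n}.
\]
Compatibility says that $\La(a,\tB n)=-2\,a\cdot n$. The \emph{dominance order}
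is defined by $h\preceq g$ if $h\in g+\tB\,\N^{K^\ex}$. If $\min a\ge0$, we denote
by $M^a$ the self-dual real simple object of $\tCw$ with class $X^a$.

By \cite[\S3]{KK19}, the map $\mathsf g^{\mathrm L}$ is a bijection from the
self-dual simple objects of $\tCw$ onto $\Z^K$. Its inverse $g\mapsto L(g)$
satisfies
\begin{gather}
[L(g)]=X^g+\sum_{n>0}c_{g,n}X^{g+\tB n},\qquad c_{g,n}\in\N[q^{\pm1/2}],
\label{eq:Laurent}\\
M^a\hconv L(g)=L(a+g),\qquad \La(M^a,L(g))=\La(a,g),\label{eq:head}
\end{gather}
where the sum is finite. In particular, the graded multiplicity of $L(g)$ in an
object is bounded by the coefficient of $X^g$ in its Laurent expansion.

We also note that
\begin{equation}\label{eq:wt}
\wt L(g)=\wt L(h)\quad\text{implies}\quad h-g\in\tB\,\Z^{K^\ex}.
\end{equation}
Indeed, the rank of $\wt\colon\Z^K\to\mathsf Q$ is the number of frozen indices,
so $h-g=\tB n$ with $n$ rational. Since $\La(a,b)\equiv(\wt a,\wt b)\bmod 2$, the
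number $-2n_j=\La(e_j,h-g)$ is even.

\subsection{PBW modules}\label{ssec:PBW}
Fix a reduced expression $(i_1,\dots,i_r)$ of $w$, with cuspidal modules
$S_1,\dots,S_r$. For $\lambda\in\N^r$, let $E_\lambda$ be the shift of
$S_r^{\lambda_r}\cdots S_1^{\lambda_1}$ whose simple head $L_\lambda$ is self-dual.
The $L_\lambda$ are all the self-dual simple modules of $\Cw$. If
$L_\lambda L_\mu$ is simple, then it is a shift of $L_{\lambda+\mu}$
(\cite{Kim12}). The central module $C$ of $\Cw$ has parameter $(1,\dots,1)$.

Let $\sB(\lambda)\subset\sB_r$ be the subalgebra generated by the $z_{k,m}$ with
$m\le\lambda_k$. Murata \cite{Mu24} proved that the quotient of $R(\beta)$ which
defines $\Cw$ is affine quasi-hereditary, with proper standard modules
$E_\lambda$ and endomorphism rings $\sB(\lambda)$. By the general theory of such
algebras (\cite{Kl15}), this has the following consequence.

\begin{thm}[\cite{Mu24,Kl15}]\label{thm:Murata}
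For each $\lambda$ there is a Serre subcategory $\mathscr C_{\le\lambda}\subset\Cw$
which contains $E_\lambda$ and has the same extension groups as $\Cw$. It has a
Serre quotient functor
$\pi\colon\mathscr C_{\le\lambda}\to\sB(\lambda)\text{\rm-gmod}$ which sends
$L_\lambda$ to $\kk$ and kills the other self-dual simple modules. The functor
$\pi$ induces isomorphisms
$\Ext^i(E_\lambda,X)\simeq\Ext^i_{\sB(\lambda)}(\kk,\pi X)$.
\end{thm}

For a simple module $L\in\Cw$, the Serre subcategory generated by $L$ is the
category of finite-dimensional graded modules over a connected graded algebra
$B(L)$. Theorem~\ref{thm:Murata} shows that
\begin{equation}\label{eq:BL}
B(L_\lambda)\text{ is a graded quotient of }\sB(\lambda).
\end{equation}

\section{Proper standard objects of a seed}\label{sec:proper}

In Sections~\ref{sec:proper}--\ref{sec:Cw} we set $\A=\tCw$ and keep the
notation of \S\ref{ssec:seeds}. An object of $\A$ is a \emph{highest weight
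object of weight $g$} if its head is $L(g)$ and all its other factors are shifts
of objects $L(h)$ with $h\prec g$.

The object $\D M^a$ is simple, and $M^a\,\D M^a$ has head $\one$. So
$\D M^a=L(-a)$ by (R1) and \eqref{eq:head}. If $\min a\ge0$ and $\min(g+a)\ge0$,
we set
\[
E_a(g)=q^{\La(a,g)/2}M^{g+a}\,\D M^a,\qquad \Psi_a=[E_a(0)] .
\]
Then $[E_a(g)]=X^g\Psi_a$, and $\Psi_a$ is a polynomial in the $y^n$ ($n\ge0$)
with constant term $1$. By (R1) and \eqref{eq:head}, $E_a(g)$ is a highest weight
object of weight $g$. For $\min b\ge0$, the evaluation of $M^b$ gives a
surjection $E_{a+b}(g)\to E_a(g)$.

\begin{lem}\label{lem:ker}
The kernel of $E_{a+b}(g)\to E_a(g)$ lies in degrees $>\min(g+2a)$.
\end{lem}

\begin{proof}
The kernel is $q^{\La(a,g)/2}M^{g+a}N\,\D M^a$, where $N=\rad E_b(0)$. Each factor
of $N$ has the form $q^eL(s)$ with $e\ge1$, $s=\tB n$ and $n>0$.

Let $q^cL(h)$ be a simple quotient of $L(s)\,\D M^a$. By \eqref{eq:adj}, $L(s)$ is
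the socle of $q^cL(h)M^a$. Hence $h=s-a$ and $c=-\La(a,s)/2$. So every factor
$q^{c'}L(h')$ of $L(s)\,\D M^a$ has $c'\ge-\La(a,s)/2$. It also has
$h'\preceq s-a$, by \eqref{eq:Laurent}. The lowest degree of $M^{g+a}L(h')$ is
\[
-\La(g+a,h')/2\ \ge\ -\La(g+a,s-a)/2 .
\]
Therefore the part of the kernel which comes from $q^eL(s)$ has degrees at least
\[
e+\tfrac12\bigl(\La(a,g)-\La(a,s)-\La(g+a,s-a)\bigr)=e+(g+2a)\cdot n .\qedhere
\]
\end{proof}

By Lemma~\ref{lem:ker}, the objects $E_a(g)_{\le d}$ stabilize as
$\min a\to\infty$. We define
\[
\bD(g)=\varprojlim_aE_a(g)\in\hA_{\preceq g},\qquad
\Psi_\sT=\lim_a\Psi_a .
\]
Only finitely many simple objects of $\A_{\preceq g}$ contribute to a given
Laurent monomial. So $\Psi_\sT$ is a well-defined power series in the $y^n$ with
coefficients in $\Z((q^{1/2}))$, and
\begin{equation}\label{eq:char}
[\bD(g)]=X^g\,\Psi_\sT .
\end{equation}
We have $\Psi_{a+b}=X^a\Psi_b[\D M^a]$. Letting $b\to\infty$ gives
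$[\D M^a]=\Psi_\sT^{-1}X^{-a}\Psi_\sT$.

\begin{prop}\label{prop:proper}\hfill
\begin{enumerate}[\rm(i)]
\item Every highest weight object of weight $g$ is a quotient of $\bD(g)$.
\item If $\min g\ge0$, then $\rad\bD(g)$ lies in degrees $>\min g$.
\item $\Ext^\bullet(\bD(g),q^dL(h))=0$ for all $d$, unless $h\succeq g$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $N$ be a highest weight object of weight $g$. We have
\begin{equation}\label{eq:top}
q^{-\La(a,g)/2}X^{g+\tB n}X^a=q^{-a\cdot n}X^{g+a+\tB n}.
\end{equation}
So, as $\min a\to\infty$, the object $q^{-\La(a,g)/2}NM^a$ has one factor
$M^{g+a}$ in degree $0$, and the degrees of all its other factors tend to
$-\infty$. For large $a$ this factor is a subobject. By \eqref{eq:adj} we get a
morphism $E_a(g)\to N$ whose composition with $N\to L(g)$ is non-zero. It is
therefore surjective.

(ii) This is Lemma~\ref{lem:ker} for $a=0$.

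(iii) By Lemma~\ref{lem:ker}, \eqref{eq:van} and \eqref{eq:adj}, we have
\[
\Ext^i(\bD(g),q^dL(h))\simeq\Ext^i\bigl(M^{g+a},\,q^{d-\La(a,g)/2}L(h)M^a\bigr)
\]
whenever $\min a$ is large. By \eqref{eq:wt} we may assume that $h-g=\tB n$. By
(R1), the highest degree of the second argument is
$d+\La(a,h-g)/2=d-a\cdot n$. If $h\not\succeq g$, then $n_j>0$ for some $j$. Taking
$a_j$ much larger than the other coordinates makes this degree negative, and
\eqref{eq:van} applies.
\end{proof}

\section{Self-extensions of cluster monomials}\label{sec:self}

Fix $d\in\N$, and let $r=\ell(w)$. In this section we compute
$\Ext^i(M^a,q^eM^a)$ for $e\le d\le\min a$.

\begin{lem}\label{lem:stab}
Let $e\le d\le\min a$ and $\min b\ge0$. Multiplication by $M^b$, on either side,
induces an isomorphism
\[
\Ext^i(M^a,q^eM^a)\simeq\Ext^i(M^{a+b},q^eM^{a+b}).
\]
\end{lem}

\begin{proof}
Under \eqref{eq:adj}, right multiplication becomes the pull-back along
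$E_b(a)\to M^a$. The kernel of this map lies in degrees $>d$ by
Lemma~\ref{lem:ker}, so \eqref{eq:van} applies. For left multiplication, apply
$*$.
\end{proof}

We denote the common dimension of these spaces by $h^{i,e}(\sT)$.

\subsection{Mutation invariance}

\begin{prop}\label{prop:mut}
We have $h^{i,e}(\sT)=h^{i,e}(\mu_k\sT)$ for every $k\in K^\ex$.
\end{prop}

\begin{proof}
Let $M_k'$ be the mutation of $M_k$. The exchange sequence gives
$M_k\hconv M'_k=M^b$ with $b_k=0$, so $M_k'=L(b-e_k)$. Choose $m\ge d$ and
$u\in\N^K$ with $u_k=0$ and $u_j\ge mb_j+d$ for $j\ne k$. Put
\[
U=M^u,\qquad V=M_k^m,\qquad V'=L(u-me_k).
\]
Up to a shift, $V'$ is the cluster monomial $(M_k')^mM^{u-mb}$ of $\mu_k\sT$. The
object $U$ commutes with $V$ and with $V'$. Moreover $V\hconv V'=U$ and
$\La(U,V)+\La(U,V')=0$. For every $n\ge0$, the self-extensions of $VU^{n+1}$
compute $h^{i,e}(\sT)$, and those of $U^{n+1}V'$ compute $h^{i,e}(\mu_k\sT)$.

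The surjection $VV'\to U$ is adjoint to an embedding $V'\to\D V\,U$, up to a
shift. Let $Q$ be its cokernel. By (R3), the factors $S$ of $Q$ satisfy
$\La(U,S)<\La(U,V')$. By (R2), the factors $S'$ of $QV$ then satisfy
$\La(U,S')<0$. By (R1), the highest degree of $QVU^n$ tends to $-\infty$ as
$n\to\infty$. Since $U^{n+1}$ is self-dual, \eqref{eq:adj} and \eqref{eq:van} give
\begin{align*}
\Ext^i(VU^{n+1},q^eVU^{n+1})
&\simeq\Ext^i\bigl(U^{n+1},q^{e+c}(\D V\,U)VU^n\bigr)\\
&\simeq\Ext^i(U^{n+1},q^{e+s}V'VU^n)
\end{align*}
for $e\le d$ and $n\gg0$. Here $c$ and $s$ do not depend on $i$, $e$ or $n$.

The same surjection is also adjoint to an embedding $V\to U\,\D^{-1}V'$. The
mirror statements of (R1)--(R3) give, in the same way,
\begin{align*}
\Ext^i(U^{n+1}V',q^eU^{n+1}V')
&\simeq\Ext^i\bigl(U^{n+1},q^{e+c'}U^nV'(U\,\D^{-1}V')\bigr)\\
&\simeq\Ext^i(U^{n+1},q^{e+s'}U^nV'V).
\end{align*}
Now $U^nV'V\simeq V'VU^n$, and this object has a simple socle. Taking $i=e=0$
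shows that $s=s'$.
\end{proof}

\subsection{The deformation algebra}
The algebra $\bigoplus_{i,e}\Ext^i_{\sB_r}(\kk,q^e\kk)$ is an exterior algebra,
with $r$ generators in each bidegree $(i,e)=(1,2m)$, $m\ge1$.

\begin{prop}\label{prop:dim}
We have $h^{i,e}(\sT)=\dim\Ext^i_{\sB_r}(\kk,q^e\kk)$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:mut}, it suffices to treat one seed. We take
$M_k=\dM[k,r\}$ for $1\le k\le r$, which lies in the canonical mutation class
(see \cite[\S4]{KKOP26}). Let $k^+$ be the next position of the letter $i_k$, and
put $M_{k^+}=\one$ and $e_{k^+}=0$ if there is none. Then
$M_k=M_{k^+}\hconv S_k$, so $S_k=L(e_k-e_{k^+})$ by \eqref{eq:head}.

Let $a_k\ge d$ for all $k$, including the frozen indices. Then $M^a=L_\lambda$,
where $\lambda_j=\sum_{k\le j,\,i_k=i_j}a_k\ge d$. Since
$\sum_j\lambda_j(e_j-e_{j^+})=a$, formula \eqref{eq:Laurent} shows that $E_\lambda$
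is a highest weight object of weight $a$. By Proposition~\ref{prop:proper}\,(i)
and (ii), $\rad E_\lambda$ lies in degrees $>d$. By \eqref{eq:van} and
Theorem~\ref{thm:Murata}, the functor $\pi$ therefore induces isomorphisms
\[
\Ext^i_{\Cw}(M^a,q^eM^a)\simeq\Ext^i_{\sB(\lambda)}(\kk,q^e\kk)
=\Ext^i_{\sB_r}(\kk,q^e\kk)\qquad(e\le d),
\]
which respect Yoneda products.

The same holds for $M^aC$. Multiplication by $C$ respects Yoneda products, and it
is injective on $\Ext^1$ by Lemma~\ref{lem:ff}. In the range $e\le d$, its source
and target have the same finite dimensions and are generated by $\Ext^1$. So it is
bijective there. The claim follows by passing to the direct limit.
\end{proof}

\begin{prop}\label{prop:def}
Let $\min a\ge d$. There is an object $\widehat M^a\in\A$, with factors $q^eM^a$
$(0\le e\le d)$, such that:
\begin{enumerate}[\rm(i)]
\item $\END(\widehat M^a)\simeq\sB_r/(\sB_r)_{>d}$, and $q^eM^a$ occurs
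$\dim(\sB_r)_e$ times;
\item $\dim\Ext^i(\widehat M^a,q^eM^a)=\delta_{i,0}\delta_{e,0}$ for $e\le d$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal S\subset\A$ be the Serre subcategory generated by $M^a$. For large
$n$, the object $M^aC^n$ lies in $\Cw$. It is a shift of some $L_\lambda$, and all
$\lambda_k$ tend to infinity with $n$. By Lemma~\ref{lem:ff} we have surjections
$B(M^aC^{n+1})\to B(M^aC^n)$. By \eqref{eq:BL}, they are bijective in degrees
$\le d$ for $n\gg0$. Fix such an $n$, with all $\lambda_k\ge d$, and write
$B=B(L_\lambda)=\sB(\lambda)/I$. Then
\[
\Ext^i_{\mathcal S}(M^a,q^eM^a)=\Ext^i_B(\kk,q^e\kk)\qquad(e\le d).
\]

Since $\mathcal S$ is a Serre subcategory, the map
$\Ext^i_{\mathcal S}\to\Ext^i_\A$ is bijective for $i=1$ and injective for $i=2$.
By Proposition~\ref{prop:dim} for $i=1$, the elements of $I$ of degree $\le d$
have no linear term. Suppose that the lowest degree $e$ of $I$ is at most $d$.
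Counting the minimal relations of the associative algebra $B$ gives
\[
\dim\Ext^2_B(\kk,q^e\kk)=\dim\Ext^2_{\sB_r}(\kk,q^e\kk)+\dim I_e .
\]
This contradicts Proposition~\ref{prop:dim} for $i=2$. So $B$ agrees with
$\sB(\lambda)$, and with $\sB_r$, in degrees $\le d$.

It follows that the composition
\[
\Ext^i_B(\kk,q^e\kk)\longrightarrow\Ext^i_{\Cw}(L_\lambda,q^eL_\lambda)
\overset{\pi}{\longrightarrow}\Ext^i_{\sB(\lambda)}(\kk,q^e\kk)
\]
is bijective for $e\le d$. This is true for all large $n$. Hence
$\Ext^i_{\mathcal S}(M^a,q^eM^a)\to\Ext^i_\A(M^a,q^eM^a)$ is injective, and so it
is bijective by Proposition~\ref{prop:dim}. Let $\widehat M^a\in\mathcal S$ be the
object which corresponds to $B/B_{>d}$. Then (i) is clear. Statement (ii) holds in
$\mathcal S$, and hence in $\A$ by the five lemma.
\end{proof}

\section{Highest weight structures on $\tCw$}\label{sec:Cw}

\begin{thm}\label{thm:Cw}
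The category $\tCw$ is an affine highest weight category over $\sB_r$ for the
dominance order of $\sT$. Its proper standard objects are the objects $\bD(g)$ of
Section~\ref{sec:proper}. If $\min b\ge0$, then
\begin{equation}\label{eq:translate}
\Delta(g+b)\simeq q^{\La(b,g)/2}M^b\Delta(g),
\end{equation}
and multiplication by $M^b$ identifies the endomorphism algebras.
\end{thm}

\begin{proof}
Fix $g$ and $d$. Choose $a$ such that $\min a\ge0$ and $\min(g+a)\ge d$. By
\eqref{eq:top}, we may also assume that all factors of $q^{-\La(a,g)/2}L(g)M^a$,
other than its socle $M^{g+a}$, have degree $<-d$. Put
\[
Y=q^{\La(a,g)/2}\,\widehat M^{g+a}\,\D M^a,\qquad \Delta_d(g)=Y_{\le d}.
\]
The object $Y$ is filtered by the objects $q^eE_a(g)$ with $0\le e\le d$, and
$q^eE_a(g)$ occurs $\dim(\sB_r)_e$ times. Also $E_a(g)_{\le d}=\bD(g)_{\le d}$.

Let $e\le d$. If $h\not\succeq g$, then $\Ext^\bullet(\Delta_d(g),q^eL(h))=0$ by
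Proposition~\ref{prop:proper}\,(iii). For $h=g$, \eqref{eq:van} and \eqref{eq:adj}
give
\begin{align*}
\Ext^i(\Delta_d(g),q^eL(g))
&\simeq\Ext^i\bigl(\widehat M^{g+a},q^{e-\La(a,g)/2}L(g)M^a\bigr)\\
&\simeq\Ext^i(\widehat M^{g+a},q^eM^{g+a}),
\end{align*}
which has dimension $\delta_{i,0}\delta_{e,0}$. Thus $\Delta_d(g)$ is the
projective cover of $L(g)$ among the objects of $\A_{\preceq g}$ with degrees
$\le d$. In particular it does not depend on $a$. The $\Delta_d(g)$ form an object
$\Delta(g)\in\hA_{\preceq g}$, which satisfies condition (b) of
Lemma~\ref{lem:crit}.

Consider the algebra map $\END(\widehat M^{g+a})\to\END(\Delta_d(g))$. The image of
a non-zero endomorphism of degree $e$ has the factor $q^eM^{g+a}$. So the image of
the induced endomorphism has the factor $q^eL(g)$, and the map is injective. By
projectivity, $\END(\Delta_d(g))$ has dimension
$[\Delta_d(g):q^eL(g)]=\dim(\sB_r)_e$ in degree $e\le d$. So the map is bijective.
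As $d$ is arbitrary, $\END(\Delta(g))\simeq\sB_r$. The filtration of $Y$ shows that
$\Delta(g)$ is free over $\sB_r$, with quotient $\bD(g)$. The first two assertions
now follow from Lemma~\ref{lem:crit}.

By (R1), the functor $q^{\La(b,g)/2}M^b(-)$ does not lower degrees on
$\A_{\preceq g}$, so it extends to $\hA_{\preceq g}$. By Lemma~\ref{lem:stab}, left
multiplication by $M^b$ takes $\widehat M^{g+a}$ to a shift of
$\widehat M^{g+a+b}$ and identifies their endomorphism algebras. This gives
\eqref{eq:translate}.
\end{proof}

\section{Highest weight structures on $\tCwv$}\label{sec:Cwv}

In this section $\cB=\tCwv$ and $\ell=\ell(w)-\ell(v)$. The symbols $L(g)$,
$\Delta(g)$ and $P_\Omega(g)$ continue to refer to $\tCw$.

\subsection{A seed and its subseed}
Let $\sS=(M_j)_{j\in J}$ be mutation equivalent to $\sS_{\underline w,v}$. By
\cite[\S6 and \S8]{KKOP26}, it is contained in a seed $\sT=(M_j)_{j\in K}$ of
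$\Cw$, in the canonical mutation class, with the following properties.
\begin{enumerate}[\rm(S1)]
\item $J^\ex\subset K^\ex$ and $\tB\,\Z^{J^\ex}\subset\Z^J$. The seed $\sS$ is a
Laurent family in $\Cwv$. In particular, the Laurent expansion of a module in
$\Cwv$ involves only the $X^g$ with $g\in\Z^J$.
\item The frozen variables of $\sS$ are convolution factors of modules
$\dM(w\La,v\La)$.
\item For $j\in K\setminus J$, we have $M_j=\dM(w\La_i,v'\La_i)$ for some $i$ and
some $v'\le v$. This module commutes with all simple modules of $\Cwv$.
\end{enumerate}
By (S2), the frozen variables of $\sS$ are invertible in $\cB$. Conversely, the
central object $C$ of $\Cwv$ is an $\sS$-monomial. It involves only frozen
variables, since it commutes with the mutations of the others.

Below, $u$ denotes an element of $\N^{K\setminus J^\ex}$. We write $u=u'+u''$ with
$u'$ supported in $J$ and $u''$ supported in $K\setminus J$. We call $u$
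\emph{large} if all its coordinates are large. For $X\in\cB$ and large $u$, the
object $XM^{u'}$ lies in $\Cwv$. So $XM^u\in\Cw$ is defined.

\begin{lem}\label{lem:simples}
The self-dual simple objects of $\cB$ can be labelled $L_v(g)$, $g\in\Z^J$, so that
\[
L_v(g)M^u\simeq q^{\La(u,g)/2}L(g+u)\qquad\text{for all large $u$.}
\]
The Laurent expansion of $L_v(g)$ has the form \eqref{eq:Laurent} with
$n\in\N^{J^\ex}$.
\end{lem}

\begin{proof}
Let $g\in\Z^J$ and $\sigma=\sum_{j\notin J^\ex}e_j$. For $u=m\sigma$ with $m\gg0$,
the object $L=L(g+u)=M^u\hconv L(g)$ commutes with $M^\sigma$
(\cite[Corollary 3.18]{KKOP21}) and lies in $\Cw$. So only vectors $n$ with
$\sigma\cdot n=0$ occur in its expansion \eqref{eq:Laurent}. By (S1), there is an
$\sS$-monomial $M^a$ such that each factor of $LM^a$ is the product of $M^{u''}$
and an $\sS$-monomial.

The $[M_j]$ are pairwise non-associated primes of the polynomial ring
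$K(\Cw)|_{q=1}$ (\cite{GLS13}). Hence $[M^{u''}]$ divides $[L]$. By
\cite[Theorem 4.1]{KK19}, we have $L\simeq L'M^{u''}$ for a simple module $L'$.
Then $L'M^a\in\Cwv$, and so $L'\in\Cwv$. Let $L_v(g)$ be the self-dual shift of
$L'(M^{u'})^{-1}$. The formula holds for all larger $u$ by (S2) and (S3). By (S1),
every simple module of $\Cwv$ has its $g$-vector in $\Z^J$. So every self-dual
simple object of $\cB$ is obtained in this way.
\end{proof}

\subsection{Restriction}
We first record a standard property of restriction functors. Let $\mathcal G$ be a
Serre subcategory of $R(\beta+\gamma)\text{-gmod}$. Suppose that
$\Res=\Res_{\beta,\gamma}$ sends each simple module of $\mathcal G$ to a module
$L_1\boxtimes L_2$, where $(L_1,L_2)$ is an unmixed pair of simple modules. Then
\begin{equation}\label{eq:Resff}
\Res\text{ is fully faithful on }\mathcal G .
\end{equation}
Indeed, for $X\in\mathcal G$ the Mackey filtration gives
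$\Res\operatorname{Ind}\Res X\simeq\Res X$. So the counit
$\operatorname{Ind}\Res X\to X$ is surjective, and $\Res$ kills its kernel. This
kernel has no non-zero map to any $Y\in\mathcal G$, and \eqref{eq:Resff} follows by
adjunction.

\begin{lem}\label{lem:bound}
For a simple module $L\in\Cwv$ and any $e$, we have $\dim\Ext^1(L,q^eL)\le\ell$.
\end{lem}

\begin{proof}
We use induction on $\ell(w)$, the case $w=\mathrm{id}$ being trivial. Take $i$ with
$s_iw<w$, and apply \cite[Proposition 3.1]{KKOP26}. If $s_iv<v$, then the
reflection functor is an equivalence $\mathscr C_{s_iw,s_iv}\simeq\Cwv$.

If $s_iv>v$, let $n=\varepsilon_i(L)$. Then
$\Res_{n\alpha_i,*}L=\langle i^n\rangle\boxtimes L'$, where $L'$ is a simple module
in $\mathscr C_{s_iw,v}$. By \eqref{eq:Resff}, $\Ext^1(L,q^eL)$ embeds into
\[
\Ext^1(\langle i^n\rangle,q^e\langle i^n\rangle)\oplus\Ext^1(L',q^eL').
\]
The first summand has dimension at most $1$, since $R(n\alpha_i)$ is a matrix
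algebra over the symmetric polynomials. The second has dimension at most $\ell-1$
by induction.
\end{proof}

Fix $u$ and put $N=M^{u''}$. Let $\cF_u\subset\Cw$ be the Serre subcategory
generated by the simple modules $L'N$, where $L'\in\Cwv$ is simple. Put
$\sZ=\sB_{\ell(v)}$.

\begin{lem}\label{lem:center}
The algebra $\sZ$ acts on the identity functor of $\cF_u$, compatibly with left
multiplication by objects of $\Cwv$. There is an exact fully faithful functor
\[
F\colon\{Y\in\cF_u\mid \sZ_{>0}Y=0\}\longrightarrow\cB
\]
with the following property. If $X\in\cB$ and $XM^{u'}\in\Cwv$, then $\sZ_{>0}$
kills $XM^u$, and $F(XM^u)\simeq X$.
\end{lem}

\begin{proof}
In the notation of (S3), we have
\[
M_j\simeq\dM(w\La_i,v\La_i)\hconv\dM(v\La_i,v'\La_i),
\]
where the first module is in $\Cwv$ and the second is in $\mathscr C_v$
(\cite{KKOP18}). Let $\phi(\gamma)$ be the sum of the coefficients of
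$v^{-1}\gamma$ in the basis of simple roots. It is positive on
$\mathrm W^*(X)\setminus\{0\}$ for $X\in\mathscr C_{*,v}$, and negative on
$\mathrm W(X)\setminus\{0\}$ for $X\in\mathscr C_v$. So $\phi$ has a unique minimum
on $\mathrm W^*(M_j)$, at $\gamma_j=v'\La_i-v\La_i$.

Let $\gamma=\sum_j u''_j\gamma_j$ and $\Res=\Res_{*,\gamma}$. By the uniqueness of
these minima, only one term of each Mackey filtration survives. So we have natural
isomorphisms
\[
\Res(XN)\simeq XC'\boxtimes N',\qquad \Res(XY)\simeq X\Res Y
\qquad(X\in\Cwv,\ Y\in\cF_u),
\]
up to shifts which depend only on the weights. Here $C'$ is a product of modules
$\dM(w\La_i,v\La_i)$, and $N'\in\mathscr C_v$. The module $N'$ is simple. Indeed, for
a simple submodule $N''\subset N'$, the product $C'N''$ surjects onto the simple
module $N$, and $\Res(C'N'')=C'\boxtimes N''$.

By \eqref{eq:Resff}, $\Res$ embeds $\cF_u$ fully faithfully into the category of
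objects of $\Cwv$ with a graded action of $B(N')$. By \eqref{eq:BL} for
$\mathscr C_v$, the algebra $B(N')$ is a quotient of $\sZ$, and hence commutative.
This defines the action of $\sZ$. If $\sZ_{>0}Y=0$, then
$\Res Y\simeq Y'\boxtimes N'$ with $Y'\in\Cwv$. We let $F(Y)$ be the appropriate
shift of $Y'(M^{u'}C')^{-1}$.
\end{proof}

\begin{lem}\label{lem:block}
If $\Ext^1_\cB(L_v(g),q^eL_v(h))\ne0$, then $h-g\in\tB\,\Z^{J^\ex}$.
\end{lem}

\begin{proof}
By \eqref{eq:wt} we have $h-g=\tB n$ with $n\in\Z^{K^\ex}$. By
Lemma~\ref{lem:center}, a non-split extension remains non-split after
multiplication by $M^u$. Lemma~\ref{lem:simples} and positivity then give
$e-u\cdot n\ge1$ for all large $u$. Hence $n_j\le0$ for $j\notin J^\ex$. Applying
$*$ gives the opposite inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\Psi_\sS$ be the part of $\Psi_\sT$ consisting of the terms $y^n$ with
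$n\in\N^{J^\ex}$. Let $\Omega\subset\Z^J$ be an ideal for the dominance order of
$\sS$, and let $g\in\Omega$. By Lemma~\ref{lem:block} we may assume that
$\Omega\subset g+\tB\,\Z^{J^\ex}$. The number $\La(u,h)$ is then the same for all
$h\in\Omega$. We renormalize $X\mapsto XM^u$ and $F$ by this shift, so that they
exchange $L_v(h)$ and $L(h+u)$.

Fix $d\in\N$. Let $H=\{h\in\Omega\mid h\succeq g\}$, which is a finite set. Let
$\Omega_u\subset\Z^K$ be the ideal generated by $\Omega+u$. The elements of
$\Omega_u$ above $g+u$ are exactly those of $H+u$. Put
\[
P=P_{\Omega_u}(g+u)_{\le d}.
\]

\smallskip\noindent
\emph{Step 1: the characters stabilize.}
Define $D_{h,h'}$ by
\[
X^h\Psi_\sS=\sum_{h'\in\Z^J}D_{h,h'}\,[L_v(h')].
\]
For $h\in H$, choose $a$ with $\min a\ge0$ and $\min(h+a)\ge d$. Then
$\bD(h+u)_{\le d}=E_a(h+u)_{\le d}$ for all $u$. The polynomial $\Psi_a$ has finitely
many terms. The coefficient of $X^{h+u+\tB n}$ in $X^{h+u}\Psi_a$ is $q^{u\cdot n}$
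times a constant. So for large $u$, the factors $L(h+u+\tB n)$ with
$n\notin\N^{J^\ex}$ have degree $>d$.

The multiplicities of the other factors are determined by the terms with
$n\in\N^{J^\ex}$. By Lemma~\ref{lem:simples}, for large $u$ we obtain
\begin{equation}\label{eq:stable}
[\bD(h+u)]\equiv\sum_{h'\in\Z^J}D_{h,h'}\,[L(h'+u)]\quad\text{modulo degrees}>d,
\end{equation}
and only $h'$ in a fixed finite subset of $\Omega$ contribute. By BGG reciprocity,
the multiplicities of the standard objects in $P$ are also independent of $u$.

Increasing a coordinate of $u$ which is frozen in $\sT$ amounts to multiplying by
an invertible object of $\tCw$. So there are arbitrarily large $u$ for which $P$
and the $\Delta(h+u)_{\le d}$ ($h\in H$) lie in $\Cw$. They then lie in $\cF_u$. We
consider only such $u$ from now on.

\smallskip\noindent
\emph{Step 2: the standard objects are free over $\sZ$.}
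For $h\in H$, the action of $\sZ$ gives an algebra map
\[
\zeta\colon\sZ\longrightarrow\END(\Delta(h+u)_{\le d})=\sB_r/(\sB_r)_{>d}.
\]
We claim that for $2m\le d$, the images of the $\ell(v)$ generators of $\sZ$ of
degree $2m$ are linearly independent modulo decomposable elements.

By \eqref{eq:translate} and Lemma~\ref{lem:center}, we may replace $h$ by $h+b$ with
$b\in\N^{J^\ex}$. So we may assume that $\min(h+u)\ge d$. By
Proposition~\ref{prop:proper}\,(ii), all factors of $\Delta(h+u)_{\le d}$ are then
shifts of $L(h+u)$. Let $\overline B$ be the quotient of $\sB_r/(\sB_r)_{>d}$ by the
ideal generated by $\zeta(\sZ_{>0})$. For $2m\le d$, the space
$\Ext^1_{\overline B}(\kk,q^{2m}\kk)$ consists of the self-extensions of $L(h+u)$ of
that degree which are killed by $\sZ_{>0}$. The functor $F$ embeds it into
$\Ext^1_\cB(L_v(h),q^{2m}L_v(h))$, which has dimension at most $r-\ell(v)$ by
Lemma~\ref{lem:bound}. Since $\sB_r$ has $r$ generators in degree $2m$, the claim
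follows.

Thus, in degrees $\le d$, we have $\sB_r\simeq\sZ\otimes\sB_\ell$. In these degrees
$\Delta(h+u)$ is free over $\sZ$, and its quotient by $\sZ_{>0}$ is free over
$\sB_\ell$. It follows that $\overline P=P/\sZ_{>0}P$ inherits the filtration of
$P$, with the objects $\Delta(h+u)$ replaced by their quotients by $\sZ_{>0}$. By
Step~1, the length of $\overline P$ does not depend on $u$.

\smallskip\noindent
\emph{Step 3: projective covers in $\cB$.}
Let $X\in\cB_\Omega$ have head $L_v(g)$ and degrees $\le d$. For large $u$, the
module $XM^u$ is killed by $\sZ_{>0}$, and it has head $L(g+u)$ because $F$ is fully
faithful. So it is a quotient of $\overline P$, and $X$ is a quotient of
$F(\overline P)$.

The object $F(\overline P)$ itself has head $L_v(g)$, and its length does not depend
on $u$. It therefore has maximal length among all such $X$. Hence it has no
non-split extension by a simple object of $\cB_\Omega$ of degree $\le d$. So it is
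the projective cover of $L_v(g)$ among the objects of $\cB_\Omega$ with degrees
$\le d$. Letting $d\to\infty$, we obtain a projective cover $P^v_\Omega(g)$ in
$\widehat\cB_\Omega$.

Let $\Delta_v(h)$ be the projective cover of $L_v(h)$ for the ideal generated by
$h$. By Step~2 and the full faithfulness of $F$, these objects form a standard
family over $\sB_\ell$, with $\bD_v(h)_{\le d}=F(\bD(h+u)_{\le d})$. So
\eqref{eq:stable} gives assertion (iii).

Enumerate $H=\{h_1,\dots,h_s\}$ compatibly with the order, with $h_1=g$. Filter
$P^v_\Omega(g)$ by the kernels of the maps to its largest quotients without factors
$L_v(h_j)$, $j>i$. Every truncation of this filtration is the image under $F$ of the
filtration of $\overline P$ in Step~2. So its $i$-th layer is a sum of shifts of
$\Delta_v(h_i)$, and its top layer is $\Delta_v(g)$. This proves (i), and (ii)
follows from Lemma~\ref{lem:crit}. \qed

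\section{Laurent expansions and the Euler form}\label{sec:app}

We now drop the subscript $v$ and work in $\cB=\tCwv$.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The only factor of $\Delta(g)$ in degree $0$ is $L(g)$, and the only factor of
$\bD(h)$ in degree $0$ is $L(h)$. So Theorem~\ref{thm:main}\,(ii) and induction on
$d$ show that $\bigoplus_i\Ext^i(L(g),q^dL(h))$ is finite-dimensional. Therefore
\[
\langle X,Y\rangle=\sum_{i,d}(-1)^iq^d\dim\Ext^i(X,q^dY^*)
\]
defines a symmetric bilinear form on the $q$-adically completed Grothendieck group.
It is continuous by \eqref{eq:van}. By Theorem~\ref{thm:main},
\[
\langle\Delta(g),\bD(h)\rangle=\delta_{g,h},\qquad
\langle\bD(g),\bD(h)\rangle=(q^2;q^2)_\infty^{\ell}\,\delta_{g,h}.
\]

Since $[\bD(g)]\equiv[L(g)]$ modulo $q$, there is a convergent expansion
$[L]=\sum_gP_g[\bD(g)]$, in which only vectors $g$ below the $g$-vector of $L$ occur.
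Taking Laurent expansions and using Theorem~\ref{thm:main}\,(iii), we get
$P_g=P_{L,g}$. Pairing with $\Delta(g)$ gives (i). Pairing with the corresponding
expansion of $[L']$ gives (ii). Assertion (iii) follows from \eqref{eq:ext1}.
\end{proof}

By \eqref{eq:head}, part (iii) is a sign-coherence property. If $L$ and $L'$ have a
non-split extension, then the integers $\La(M_j,L)-\La(M_j,L')$ are all $\ge0$ or all
$\le0$ as $M_j$ runs over any one cluster.

\begin{example}
Suppose that $\sS$ has a single exchangeable index $k$. This holds for $\Cw$ when
$w$ is the longest element of type $A_2$, where $\ell=3$. It also holds for the
category $\mathscr C_{w_0,s_2s_3}$ of type $A_3$ considered in \cite{KKOP26}, where
$\ell=4$.

Apply (R3) to $M^uL(-e_j)$, with $u$ large. The head is a monomial in $\sT$ if
$j\ne k$, and it is $M'_k$ times such a monomial if $j=k$. So the part of
$\Psi_{e_j}$ which involves only $y=y^{e_k}$ is $1+\delta_{j,k}\,qy$. From
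$\Psi_{a+b}=X^a\Psi_bX^{-a}\Psi_a$ we get
\[
\Psi_\sS=\prod_{m\ge0}(1+q^{2m+1}y),\qquad
\Psi_\sS^{-1}=\sum_{n\ge0}\frac{(-q)^ny^n}{(q^2;q^2)_n},
\]
which is the quantum dilogarithm. Corollary~\ref{cor:main}\,(ii) gives
\begin{align*}
\sum_{i,d}(-1)^iq^d\dim\Ext^i(\one,q^d\one)
&=(q^2;q^2)_\infty^{\ell}\sum_{n\ge0}\frac{q^{2n}}{(q^2;q^2)_n^2}\\
&=1-(\ell-1)q^2+\cdots.
\end{align*}
The coefficient $\ell-1$ is the number of frozen variables.
\end{example}

\end{document}
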